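\documentclass[reqno]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{bm}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\bk}{\bm{k}}
\newcommand{\bth}{\bm{\theta}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The error term in Griffiths' conjecture]{Counterexamples to Griffiths' conjecture with logarithmic error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a normal crossings divisor in $\PP^n$ and let $f$ be an algebraically nondegenerate entire curve. Griffiths' conjecture, with the classical error term of Nevanlinna theory, predicts that
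\[m_f(r,D)\le (n+1)T_f(r)+O\bigl(\log (rT_f(r))\bigr)\]
for all $r$ outside a set of finite measure. We disprove this for every $n\ge 2$, taking $D$ to be the union of a quadric and $n$ hyperplanes. In fact the inequality fails when the logarithm is replaced by any prescribed function of smaller order than $T_f(r)$. Thus the weaker conjecture with error term $\varepsilon T_f(r)$, which remains open, is best possible if it is true. We also prove the corresponding statement for rational points in the plane, and so disprove Lang's logarithmic refinement of Vojta's conjecture for a conic and two lines.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.Intro}

In 1972 Griffiths \cite{Grif1972} proposed that the second main theorem for entire curves should extend from hyperplanes to divisors with normal crossings. For projective space, and in the form stated by Lang \cite[Chapter VIII]{Lang1991} and Vojta \cite[\S 15]{Vojt2011}, the conjecture is as follows. If $D\subseteq\PP^n$ has simple normal crossings, and if $f:\C\to\PP^n$ is holomorphic and algebraically nondegenerate (that is, its image is Zariski dense), then
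\begin{equation}\label{eqn.Griffiths}
m_f(r,D)\le (n+1)T_f(r)+O\bigl(\log(rT_f(r))\bigr)
\end{equation}
for all $r$ outside a set of finite measure. Here $T_f$ and $m_f$ are the characteristic and proximity functions, whose definitions are recalled in Section \ref{sec.Background}. Inequality \eqref{eqn.Griffiths} is Nevanlinna's theorem when $n=1$, and Cartan's theorem \cite{Cart1933} when $D$ is a union of hyperplanes. Its analogues hold, with the same error term, for equidimensional maps \cite{CarlGrif1972} and for curves in semi-abelian varieties \cite{NWY2002}.

We will show that \eqref{eqn.Griffiths} is false in every dimension $n\ge2$. Let $D_n\subseteq\PP^n$ be the divisor
\begin{equation}\label{eqn.Divisor}
X_0\,(X_1-X_2)\,X_3\cdots X_n\,\bigl(X_1X_2+X_0^2+X_3^2+\cdots+X_n^2\bigr)=0 .
\end{equation}
It consists of $n$ hyperplanes and a smooth quadric, and it has simple normal crossings. In particular $D_2$ is a conic together with two lines.

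\begin{theorem}\label{thm.Main}
Let $n\ge 2$, and let $\varphi:[0,\infty)\to\R$ be any function with $\varphi(t)/t\to0$ as $t\to\infty$. There is an algebraically nondegenerate holomorphic curve $f:\C\to\PP^n$, with $T_f(r)\asymp r$, such that
\begin{equation}\label{eqn.Main}
m_f(r,D_n)\ge (n+1)T_f(r)+\varphi\bigl(T_f(r)\bigr)
\end{equation}
for all $r$ in a set whose upper density and upper logarithmic density are both equal to one.
\end{theorem}

The choice $\varphi(t)=t^{1/2}$ already contradicts \eqref{eqn.Griffiths}. Proximity functions are additive and bounded below, so \eqref{eqn.Griffiths} also fails for every normal crossings divisor which contains $D_n$. This gives counterexamples of every degree at least $n+2$. For smaller degrees \eqref{eqn.Griffiths} follows from the first main theorem.

Here is an outline of the construction when $n=2$. A curve $f=[1:x:y]$ with $xy=e^{2z}-1$ omits the conic and the line $X_0=0$, so these two components contribute exactly $3T_f(r)+O(1)$ to the proximity function. Any contribution from the remaining line $X_1=X_2$ is therefore an excess, and our task is to make $x/y$ close to $1$. We are free to share the zeros of $e^{2z}-1$ between $x$ and $y$ as we please. If they are shared equally, in a pattern of period about $N$, then after normalization $x/y-1$ decays at least like $e^{-\re z/N}$ in the right half-plane. The excess is then at least of order $T_f(r)/N$, but the curve is algebraically degenerate. A pattern which is a limit of periodic ones gives a nondegenerate curve, and this curve inherits the excess of each periodic approximant over as long a range of radii as we like. When $n\ge3$ the role of the period is played by the denominators of rational approximations to a vector of frequencies.

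At the cost of a smaller excess, we can make \eqref{eqn.Griffiths} fail at every large radius.

\begin{theorem}\label{thm.Power}
Let $n\ge2$, and put $\kappa=1/2$ if $n=2$ and $\kappa=1/(n-1)$ if $n\ge3$. There are an algebraically nondegenerate holomorphic curve $f:\C\to\PP^n$ of finite order and a constant $c>0$ such that, for all large $r$,
\[m_f(r,D_n)\ge(n+1)T_f(r)+c\,T_f(r)^{\kappa}.\]
When $n=2$ one may take
\begin{equation}\label{eqn.Explicit}
f(z)=\left[\,1\ :\ \bigl(e^{\pi\iu z^2}-1\bigr)\frac{e^{\pi\iu z}+1}{e^{\pi\iu z}-1}\ :\ \bigl(e^{\pi\iu z^2}+1\bigr)\frac{e^{\pi\iu z}-1}{e^{\pi\iu z}+1}\,\right].
\end{equation}
\end{theorem}

The use of the pair $(z,z^2)$ in \eqref{eqn.Explicit} is borrowed from Noguchi, Winkelmann and Yamanoi \cite{NWY2002,NWY2008}, and their examples are the closest earlier work that we know. They show that, for curves in semi-abelian varieties, the error term cannot remain logarithmic once the counting function is truncated at level one. The curves in question pass very often through a single point. After blowing up that point, such curves also violate the untruncated inequality with logarithmic error, on a variety for which $K+D$ is the exceptional divisor. Theorems \ref{thm.Main} and \ref{thm.Power} involve neither truncation nor blowing up, and $K_{\PP^n}+D_n$ is ample. We have not found a counterexample to \eqref{eqn.Griffiths} on $\PP^n$ in the literature. In the positive direction, every entire curve which omits all of $D_n$ is known to be algebraically degenerate \cite{NWY2007}.

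The arithmetic counterpart of \eqref{eqn.Griffiths} is Vojta's conjecture \cite{Vojt1987}. For a normal crossings divisor $D\subseteq\PP^n$ over $\Q$, a finite set of places $S$, and $\varepsilon>0$, it predicts that
\begin{equation}\label{eqn.Vojta}
m_S(P,D)\le (n+1+\varepsilon)h(P)+O(1)
\end{equation}
for all rational points $P$ outside a proper Zariski closed set. Lang conjectured that $\varepsilon h(P)$ can be replaced by a multiple of $\log h(P)$; see \cite[Chapter IX]{Lang1991} and the discussion in \cite{Past2018}. This too fails for a conic and two lines.

\begin{theorem}\label{thm.Arith}
Let $p$ be a prime and let $S=\{\infty,p\}$. For every odd $M\ge3$ there is an irreducible plane curve $C_M$ of degree $M$ which contains infinitely many rational points $P\notin D_2$ with
\begin{equation}\label{eqn.Arith}
m_S(P,D_2)\ge\Bigl(3+\frac1M\Bigr)h(P)-2 .
\end{equation}
Consequently, for every $\varphi$ as in Theorem \ref{thm.Main}, the rational points which satisfy $m_S(P,D_2)\ge 3h(P)+\varphi(h(P))$ are Zariski dense in $\PP^2$.
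\end{theorem}

In particular the exceptional set in \eqref{eqn.Vojta} must contain $C_M$ whenever $M<1/\varepsilon$. For hyperplanes, by contrast, it can be chosen independently of $\varepsilon$ \cite{Vojt1989}. Dependence on $\varepsilon$ is familiar on blow-ups of tori, where \eqref{eqn.Vojta} becomes a bound for greatest common divisors \cite{Silv2005}, and a logarithmic error term has long been known to be impossible in the $abc$ conjecture \cite{StewTijd1986}. Vojta's conjecture for a conic and two lines has been studied over function fields by Corvaja and Zannier \cite{CorvZann2008}.

We should be clear about what is not proved here. Griffiths' conjecture is also often stated with $\varepsilon T_f(r)$ in place of the logarithm. Our results do not contradict that version, or its consequences for defects and algebraic degeneracy, or \eqref{eqn.Vojta} itself. They show that the error terms $\varepsilon T_f(r)$ and $\varepsilon h(P)$ cannot be improved. Also, our divisors are reducible, and we do not know whether \eqref{eqn.Griffiths} can fail for a smooth hypersurface.

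\noindent\textbf{Notation:} The symbols $O$, $\ll$ and $\asymp$ have their usual meanings. Implied constants may depend on the curve under discussion, but never on $z$, on $r$, or on the index $j$ of a range of radii. We write $\langle g\rangle_r$ for the mean of a function $g$ over the circle $|z|=r$, and we put $d=n-2$. For a vector $\bk$ of non-negative integers, $|\bk|$ is the sum of its entries and $\bk!$ is the product of their factorials.

\section{Background from Nevanlinna theory}\label{sec.Background}

Let $f=[f_0:\cdots:f_n]$, where the $f_l$ are entire and have no common zero, and write $\|f\|=\max_l|f_l|$. Let $D$ be defined by a form $F$, with $F(f)\not\equiv0$. The characteristic and proximity functions are
\[T_f(r)=\bigl\langle\log\|f\|\bigr\rangle_r,\qquad m_f(r,D)=\Bigl\langle\log\frac{\|f\|^{\deg F}}{|F(f)|}\Bigr\rangle_r .\]
Other standard normalizations change these by $O(1)$, which is immaterial. We call
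\[E_f(r)=m_f(r,D_n)-(n+1)T_f(r)\]
the \textit{excess} of $f$.

To see that $D_n$ has simple normal crossings, substitute $X_1=Y_1+Y_2$ and $X_2=Y_1-Y_2$ in \eqref{eqn.Divisor}. The hyperplanes become coordinate hyperplanes, and the quadric becomes a nondegenerate diagonal one. At any point the gradient of a diagonal quadratic form vanishes in those coordinates which vanish at the point. Since this gradient is not zero, it is linearly independent of the gradients of the hyperplanes through the point.

All of our curves will have the form
\begin{equation}\label{eqn.Shape}
\begin{gathered}
f=[1:x:y:v_1:\cdots:v_d],\\
\text{where } v_1,\ldots,v_d \text{ and } u=xy+1+v_1^2+\cdots+v_d^2 \text{ have no zeros.}
\end{gathered}
\end{equation}
Such a curve is algebraically nondegenerate if and only if $x,y,v_1,\ldots,v_d$ are algebraically independent over $\C$. Our first lemma reduces the study of the excess to the study of $x/y$.

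\begin{lemma}\label{lem.Excess}
Let $f$ be as in \eqref{eqn.Shape}, with $x\not\equiv y$. If $|x/y-1|\le e^{-A}$ on an arc which occupies a proportion $\beta$ of the circle $|z|=r$, then
\[E_f(r)\ge\beta A-O(1),\]
with an implied constant depending only on $f$. Furthermore, if $u=e^{2z}$ then $T_f(r)\ge r/\pi-O(1)$.
\end{lemma}

\begin{proof}
The form in \eqref{eqn.Divisor} has degree $n+2$, and its value on $f$ is $(x-y)v_1\cdots v_du$. The function $\log|v_1\cdots v_du|$ is harmonic, so its mean over $|z|=r$ does not depend on $r$. Therefore
\[E_f(r)=\Bigl\langle\log\frac{\|f\|}{|x-y|}\Bigr\rangle_r+O(1).\]
The function being averaged is at least $-\log2$ everywhere. It is at least $A$ on the arc, because $\|f\|\ge|y|$. This proves the first statement. For the second, we have $\|f\|\ge1$ and $|u|\le n\|f\|^2$, so that $\log\|f\|\ge\max(\re z,0)-O(1)$.
\end{proof}

Now let $\varphi$ be as in Theorem \ref{thm.Main}. For each integer $N\ge2$ we fix a number $\rho(N)$ such that
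\begin{equation}\label{eqn.Rho}
\rho(N)\ge N^2\qquad\text{and}\qquad\varphi(t)\le t/N^2\quad\text{for all } t\ge\rho(N)^{1/2}.
\end{equation}
The next lemma isolates what has to be constructed.

\begin{lemma}\label{lem.Scales}
Let $2\le N_1<N_2<\cdots$ be integers, and put $r_j=\rho(N_j)$. Suppose that $T_f(r)\asymp r$ and that, for every $j$,
\begin{equation}\label{eqn.Scales}
E_f(r)\ge\frac{r}{12N_j}-O(1)\qquad(r_j\le r\le r_j^{\,j}).
\end{equation}
Then \eqref{eqn.Main} holds on a set whose upper density and upper logarithmic density are equal to one.
\end{lemma}

\begin{proof}
Let $j$ be large and let $r_j\le r\le r_j^{\,j}$. Then $T_f(r)\ge r_j^{1/2}$, so by \eqref{eqn.Rho} we have $\varphi(T_f(r))\le T_f(r)/N_j^2\le r/(24N_j)$. Since $r/N_j\ge N_j$, the term $O(1)$ in \eqref{eqn.Scales} is also at most $r/(24N_j)$. Hence \eqref{eqn.Main} holds on $[r_j,r_j^{\,j}]$ for all large $j$, and the union of these intervals has the stated densities.
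\end{proof}

\section{The plane: proofs of Theorems \ref{thm.Main} and \ref{thm.Power} for $n=2$}\label{sec.Plane}

We begin with the explicit curve, for which the verification is short.

\noindent\emph{Proof of Theorem \ref{thm.Power} for $n=2$:}\quad Write $\xi=e^{\pi\iu z}$ and $\eta=e^{\pi\iu z^2}$, so that the curve \eqref{eqn.Explicit} is $[1:x:y]$ with
\[x=(\eta-1)\frac{\xi+1}{\xi-1},\qquad y=(\eta+1)\frac{\xi-1}{\xi+1}.\]
The zeros of $\xi-1$ are the even integers, they are simple, and $\eta=1$ at each of them. The zeros of $\xi+1$ are the odd integers, they are simple, and $\eta=-1$ at each of them. Thus $x$ and $y$ are entire, and $xy+1=\eta^2$ has no zeros. Since $x$ and $y$ are rational functions of $\xi$ and $\eta$, we have $T_f(r)\ll r^2$.

On the ray $z=re^{-\pi\iu/4}$ we have $|\eta^a\xi^b|=\exp(\pi ar^2+\pi br/\sqrt2)$. Distinct monomials in $\xi$ and $\eta$ therefore have different rates of growth, and so $\xi$ and $\eta$ are algebraically independent. Now $\eta$ is algebraic over $\C(x,y)$, and $\xi\in\C(x,\eta)$. It follows that $x$ and $y$ are algebraically independent.

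On the arc $-\pi/3\le\arg z\le-\pi/6$ of the circle $|z|=r$ we have $|\xi|\ge e^{\pi r/2}$ and $|\eta|\ge e^{\pi r^2/2}$. Hence, for $r\ge1$,
\[\frac xy=\frac{\eta-1}{\eta+1}\left(\frac{\xi+1}{\xi-1}\right)^2=1+O(e^{-\pi r/2})\]
on this arc. Lemma \ref{lem.Excess} gives $E_f(r)\ge\pi r/24-O(1)$, and so $E_f(r)\gg T_f(r)^{1/2}$ for large $r$, as required.

\noindent\emph{Proof of Theorem \ref{thm.Main} for $n=2$:}\quad Let $N_1=2$. Having chosen $N_j$, put $r_j=\rho(N_j)$ and let $N_{j+1}$ be a power of $2$ with
\begin{equation}\label{eqn.Lacunary}
N_{j+1}\ge\exp(r_j^{\,j}).
\end{equation}
In particular $N_{j+1}\ge2N_j$. Define
\begin{equation}\label{eqn.Rj}
R_j(z)=\frac{e^{z/N_j}+e^{\pi\iu/N_j}}{e^{z/N_j}+1},\qquad\text{so that}\qquad|R_j(z)-1|\le\frac{\pi/N_j}{|e^{z/N_j}+1|}.
\end{equation}
The poles of $R_j$ are the points $\pi\iu k$, where $k$ is an odd multiple of $N_j$, and its zeros are the corresponding points $\pi\iu(k+1)$. All of them are simple. If $|z|\le N_j$ then $\re e^{z/N_j}>0$, and therefore
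\begin{equation}\label{eqn.Tail}
|R_j(z)-1|\le\pi/N_j\qquad(|z|\le N_j).
\end{equation}
It follows that $R=\prod_{j\ge1}R_j$ converges to a meromorphic function on $\C$. The $N_j$ are distinct powers of $2$, so no two factors have a common pole or a common zero. Thus the poles of $R$ are simple and lie at even multiples of $\pi\iu$, while its zeros are simple and lie at odd multiples of $\pi\iu$. Consequently
\[x=(e^z-1)R\qquad\text{and}\qquad y=(e^z+1)/R\]
are entire, and $xy+1=e^{2z}$. Let $f=[1:x:y]$.

First we show that $f$ is algebraically nondegenerate. If it is not, then $\C(x,y)$ has transcendence degree one, so $g=x/y$ is algebraic over $\C(e^{2z})$. The functions $g(z+2\pi\iu l)$, for $l\in\Z$, are roots of the same polynomial over this field, and so two of them coincide. Thus $g$ has a period $2\pi\iu L$, with $L$ a positive integer. Since $g(0)=0$, it follows that $g(\pi\iu k)=0$ whenever $2L$ divides $k$. But $2L$ divides an odd multiple $k$ of $N_j$ once $j$ is large, and $g=R^2(e^z-1)/(e^z+1)$ has a pole at $\pi\iu k$. This is a contradiction.

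Next we estimate $T_f$. Let $G$ be the set of $z$ for which $|\re z|\ge1$ or $\im z\in\pi(\Z+\frac12)$. We claim that $|e^{z/N_j}+1|\ge1/(2N_j)$ on $G$. In the first case the left hand side is at least $1-e^{-1/N_j}$. In the second, $e^{z/N_j}$ makes an angle of at least $\pi/(2N_j)$ with the negative real axis, so the left hand side is at least $\sin(\pi/(2N_j))$. This proves the claim, and \eqref{eqn.Rj} now gives $|R_j|\le1+2\pi<8$ on $G$. Since
\[|R_j(z)^{-1}-1|\le\frac{\pi/N_j}{|e^{(z-\pi\iu)/N_j}+1|}\]
and $G$ is invariant under translation by $\pi\iu$, we also have $|R_j^{-1}|<8$ on $G$. Moreover $|R_j^{\pm1}|\le1+\pi/N_j$ when $N_j\ge|z|+\pi$, and this covers all but at most $\log_2(|z|+\pi)$ values of $j$. Hence $|R^{\pm1}|\ll(|z|+\pi)^3$ on $G$, and so $|x|,|y|\ll e^{2|z|}$ there. The complement of $G$ is a union of rectangles of bounded diameter, whose boundaries lie in $G$. By the maximum principle the last bound holds on all of $\C$. Together with Lemma \ref{lem.Excess}, this shows that $T_f(r)\asymp r$.

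Finally, suppose that $|z|=r$, with $r_j\le r\le r_j^{\,j}$, and that $|\arg z|\le\pi/3$. Then $\re z\ge r/2\ge N_j$. For $l\le j$ we have $|e^{z/N_l}+1|\ge\frac12e^{r/(2N_j)}$. For $l>j$ we may use \eqref{eqn.Tail}, since $N_{j+1}\ge e^r$ by \eqref{eqn.Lacunary}. Therefore
\[\sum_{l\ge1}|R_l(z)-1|\le e^{-r/(2N_j)}\sum_{l\le j}\frac{2\pi}{N_l}+\sum_{l>j}\frac{\pi}{N_l}\le4\pi e^{-r/(2N_j)},\]
and it follows that
\[\frac xy=\frac{e^z-1}{e^z+1}\,R^2=1+O\bigl(e^{-r/(2N_j)}\bigr).\]
Lemma \ref{lem.Excess}, with $\beta=1/3$, gives $E_f(r)\ge r/(6N_j)-O(1)$. An application of Lemma \ref{lem.Scales} now proves Theorem \ref{thm.Main} for $n=2$.

We remark that both constructions apply to every plane curve with simple normal crossings whose components include a line, a smooth conic, and a third curve $F=0$ of any degree. Coordinates can be chosen so that the line and the conic are $X_0=0$ and $X_1X_2+X_0^2=0$. As there are no triple points, the third curve passes through a point $[0:\mu:\mu^{-1}]$ with $\mu\in\C^\times$. Replace $f$ by $[1:\mu x:\mu^{-1}y]$, which still omits the line and the conic. On the arcs used above we then have $|F(f)|/\|f\|^{\deg F}\ll|x/y-1|+1/|y|$, and the second term is absorbed by our bounds for the first.

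\section{Higher dimensions: proofs of Theorems \ref{thm.Main} and \ref{thm.Power} for $n\ge3$}\label{sec.Higher}

Now let $d=n-2\ge1$. Suppose that $\bth\in(0,1)^d$ and that $1,\theta_1,\ldots,\theta_d$ are linearly independent over $\Q$. Put $\delta=1/(30d)$ and
\[v_l(z)=\delta^{1/2}e^{\theta_lz/2}\quad(1\le l\le d),\qquad q(z)=\sum_{l=1}^dv_l(z)^2=\delta\sum_{l=1}^de^{\theta_lz}.\]
To obtain a curve of the form \eqref{eqn.Shape} we will factor $e^{2z}-1-q$. The zeros of this function are no longer periodic, so in place of an explicit product we use the classical Wiener--Hopf device of splitting a series according to the signs of its frequencies. The quality of the result is governed by
\[\Delta(K)=\min\bigl\{|\bk\cdot\bth-m|:\ \bk\in\Z_{\ge0}^d,\ |\bk|\le K,\ m\ge1\text{ odd}\bigr\}.\]

\begin{lemma}\label{lem.Factor}
There are entire functions $x$ and $y$ with $xy+1+q=e^{2z}$ such that the curve $f=[1:x:y:v_1:\cdots:v_d]$ is algebraically nondegenerate and $T_f(r)\asymp r$. Moreover, for all $K\ge1$ and $\re z>1$,
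\begin{equation}\label{eqn.Ratio}
|x/y-1|\ll e^{-\Delta(K)(\re z-1)}+2^{-K},
\end{equation}
with an absolute implied constant.
\end{lemma}

\begin{proof}
Write $\sigma=\re z$. For $\sigma\le2$ we have $|q|\le e^2/30<1/4$, and for $\sigma\ge1$ we have $|(1+q)e^{-2z}|\le e^{-2}+e^{-1}/30<1/4$. Using principal branches, we may therefore define
\[s=(1+q)^{1/2}\quad(\sigma\le2),\qquad W=e^z\bigl(1-(1+q)e^{-2z}\bigr)^{1/2}\quad(\sigma\ge1).\]
In the strip $1\le\sigma\le2$ we have $|se^{-z}|<1/2$, and the function
\[\psi=\frac12\log\frac{1-se^{-z}}{1+se^{-z}}=-\sum_{m\ge1\text{ odd}}\frac{(1+q)^{m/2}e^{-mz}}{m}\]
satisfies
\begin{equation}\label{eqn.Glue}
We^{\psi}=e^z-s,\qquad We^{-\psi}=e^z+s .
\end{equation}
Expanding the powers of $1+q$ gives
\[\psi(z)=\sum_{m,\bk}a_{m,\bk}\,e^{(\bk\cdot\bth-m)z},\qquad a_{m,\bk}=-\frac1m\binom{m/2}{|\bk|}\frac{|\bk|!}{\bk!}\,\delta^{|\bk|},\]
where $m$ runs over the positive odd integers and $\bk$ over $\Z_{\ge0}^d$. To justify the expansion, note that $\sum_{l\ge0}\bigl|\binom{m/2}{l}\bigr|t^l\le(1-t)^{-m/2}$ for $0\le t<1$. Taking $t=2q(\sigma)<1/2$, we find that
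\begin{equation}\label{eqn.Majorant}
\sum_{m,\bk}2^{|\bk|}\,|a_{m,\bk}|\,e^{(\bk\cdot\bth-m)\sigma}\le\sum_{m\ge1\text{ odd}}\Bigl(\frac{\sqrt2}{e}\Bigr)^m<1\qquad(1\le\sigma\le2).
\end{equation}

By our hypothesis on $\bth$, the frequencies $\bk\cdot\bth-m$ are distinct and nonzero. Write $\psi=\psi_++\psi_-$, where $\psi_+$ collects the terms with positive frequency and $\psi_-$ those with negative frequency. By \eqref{eqn.Majorant}, the series $\psi_+$ converges uniformly for $\sigma\le2$, the series $\psi_-$ converges uniformly for $\sigma\ge1$, and each is bounded by $1$ in its half-plane. Define
\[x=\begin{cases}(e^z-s)e^{-\psi_+}&(\sigma<2),\\ We^{\psi_-}&(\sigma>1),\end{cases}\qquad
y=\begin{cases}(e^z+s)e^{\psi_+}&(\sigma<2),\\ We^{-\psi_-}&(\sigma>1).\end{cases}\]
The two definitions agree on the overlap, by \eqref{eqn.Glue}. Thus $x$ and $y$ are entire, and $xy=e^{2z}-1-q$. It is clear that $\|f\|\ll\max(1,e^\sigma)$, and with Lemma \ref{lem.Excess} this gives $T_f(r)\asymp r$.

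For $\sigma>1$ we have $x/y=e^{2\psi_-}$. Separate the terms of $\psi_-$ with $|\bk|\le K$ from the others, and apply \eqref{eqn.Majorant} at $\sigma=1$. This gives
\[|\psi_-(z)|\le e^{-\Delta(K)(\sigma-1)}+2^{-K},\]
from which \eqref{eqn.Ratio} follows. It also shows that $\psi_-$ and $g=x/y-1$ tend to zero as $\sigma\to\infty$, uniformly in $\im z$.

It remains to prove nondegeneracy. The $n-1$ functions $e^{2z},v_1,\ldots,v_d$ are algebraically independent, because their exponents are linearly independent over $\Q$, and they lie in $\C(x,y,v_1,\ldots,v_d)$. Suppose that $f$ is degenerate. Then $g$ is algebraic over the field which they generate, so there is a relation
\[\sum_{l\in I}A_l\,g^l=0 .\]
Here $I$ is a nonempty finite set of non-negative integers, and each $A_l$ is a nonzero finite linear combination of exponentials with real frequencies. If $\mu_l$ is the largest frequency in $A_l$, then $|A_l(z)|\asymp e^{\mu_l\sigma}$ for large $\sigma$. At any point where $\sigma$ is large and $g(z)\ne0$, the two largest terms in the relation must be of comparable size. Hence $|g(z)|\asymp e^{\lambda\sigma}$, where $\lambda$ is one of the finitely many numbers $(\mu_{l'}-\mu_l)/(l-l')$ with $l\ne l'$. Since $g\to0$ uniformly, only negative values of $\lambda$ can occur when $\sigma$ is large. We conclude that there is a $c>0$ such that, for large $\sigma$,
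\[|\psi_-(z)|\ll|g(z)|\ll e^{-c\sigma}.\]
Now if $\lambda=\bk\cdot\bth-m<0$, then by uniform convergence
\[a_{m,\bk}\,e^{\lambda\sigma}=\lim_{Y\to\infty}\frac1{2Y}\int_{-Y}^{Y}\psi_-(\sigma+\iu t)\,e^{-\iu\lambda t}\,dt\ \ll\ e^{-c\sigma}.\]
Letting $\sigma\to\infty$, we see that $a_{m,\bk}=0$ whenever $-c<\bk\cdot\bth-m<0$. However, the positive multiples of $\theta_1$ are dense modulo $2$, so there are pairs $(m,\bk)$ in this range. None of the $a_{m,\bk}$ is zero, because $m/2$ is not an integer. This contradiction shows that $f$ is nondegenerate.
\end{proof}

On the arc $|\arg z|\le\pi/3$ of the circle $|z|=r$ we have $\re z\ge r/2$. Combining Lemmas \ref{lem.Excess} and \ref{lem.Factor}, we obtain
\begin{equation}\label{eqn.KeyEstimate}
E_f(r)\ge\frac13\min\Bigl(\Delta(K)\Bigl(\frac r2-1\Bigr),\ K\log2\Bigr)-O(1),
\end{equation}
uniformly for $r\ge4$ and $K\ge1$. The two theorems now follow from two different choices of $\bth$.

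\noindent\emph{Proof of Theorem \ref{thm.Power} for $n\ge3$:}\quad Take $\theta_l=2^{-l/(d+1)}$, so that $1,\theta_1,\ldots,\theta_d$ is a basis for a number field of degree $d+1$. Suppose that $|\bk|\le K$, that $m$ is odd, and that $|\bk\cdot\bth-m|\le1$. Then $2(\bk\cdot\bth-m)$ is a nonzero algebraic integer, and each of its conjugates has modulus at most $6K$. Its norm has modulus at least $1$, and therefore $\Delta(K)\ge\frac12(6K)^{-d}$. Taking $K=r^{1/(d+1)}$ in \eqref{eqn.KeyEstimate} gives, for all large $r$,
\[E_f(r)\gg r^{1/(d+1)}\gg T_f(r)^{1/(n-1)},\]
as required.

\noindent\emph{Proof of Theorem \ref{thm.Main} for $n\ge3$:}\quad Let $H_1,H_2,\ldots$ be a list of the rational affine hyperplanes in $\R^d$. We construct a decreasing sequence of closed cubes $B_j$ with nonempty interiors, starting from any such cube $B_0\subseteq(0,1)^d$ and from $N_0=1$.

Suppose that $B_{j-1}$ and $N_{j-1}$ have been chosen. The points $2\bm{b}/N$, with $\bm{b}\in\Z^d$ and $N>N_{j-1}$ odd, are dense in $\R^d$. Choose one of them, say $2\bm{b}_j/N_j$, which lies in the interior of $B_{j-1}$ and not on $H_j$, and put $r_j=\rho(N_j)$. For every $\bk$ and every odd $m$ the integer $2\bk\cdot\bm{b}_j-mN_j$ is odd, and so
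\[\Bigl|\bk\cdot\frac{2\bm{b}_j}{N_j}-m\Bigr|\ge\frac1{N_j}.\]
Let $B_j\subseteq B_{j-1}$ be a cube centered at $2\bm{b}_j/N_j$ which does not meet $H_j$ and has side length at most $1/(N_jr_j^{\,j})$.

Now let $\bth$ be the point common to all of the $B_j$. It lies on no $H_j$, so $1,\theta_1,\ldots,\theta_d$ are linearly independent over $\Q$. By construction, $\Delta(r_j^{\,j})\ge1/(2N_j)$ for every $j$. Taking $K=r_j^{\,j}$ in \eqref{eqn.KeyEstimate}, we find that
\[E_f(r)\ge\frac{r}{12N_j}-O(1)\qquad(r_j\le r\le r_j^{\,j}).\]
This is \eqref{eqn.Scales}, and Theorem \ref{thm.Main} follows from Lemma \ref{lem.Scales}.

\section{Proof of Theorem \ref{thm.Arith}}\label{sec.Arith}

Let $P=[X_0:X_1:X_2]$ have coprime integer coordinates, and write $\|P\|_\nu=\max_l|X_l|_\nu$ for each place $\nu$ of $\Q$. With $F$ the quartic form in \eqref{eqn.Divisor}, the height and the proximity function are
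\[h(P)=\log\|P\|_\infty,\qquad m_S(P,D_2)=\sum_{\nu\in S}\log\frac{\|P\|_\nu^4}{|F(P)|_\nu}.\]

For odd $M\ge3$ put
\[x(w)=(w^M-1)\frac{w+1}{w-1},\qquad y(w)=(w^M+1)\frac{w-1}{w+1}.\]
These are monic polynomials of degree $M$ with integer coefficients, and they satisfy
\begin{equation}\label{eqn.Identities}
xy+1=w^{2M},\qquad x-y=\frac{4w^{M+1}-2w^2-2}{w^2-1}=4w^{M-1}+\cdots .
\end{equation}
Let $C_M$ be the closure of the image of the map $w\mapsto[1:x(w):y(w)]$. The degree $[\C(w):\C(x,y)]$ divides both $\deg x=M$ and $\deg(x-y)=M-1$. The map is therefore birational onto its image, and $C_M$ is an irreducible curve of degree $M$.

Now take $w=p^k$, with $k$ large, and let $P=[1:x(w):y(w)]$. Then $F(P)=(x-y)w^{2M}\ne0$. Since $\|P\|_p=1$, $|w|_\infty|w|_p=1$ and $|x-y|_p\le1$, we have
\[m_S(P,D_2)\ge4h(P)-\log|x-y|.\]
By \eqref{eqn.Identities}, as $k\to\infty$,
\[h(P)=M\log w+o(1),\qquad\log|x-y|=(M-1)\log w+\log4+o(1).\]
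Since $\log4<2$, this proves \eqref{eqn.Arith} for all large $k$.

For each fixed $M$ we have $h(P)/M-2\ge\varphi(h(P))$ once $k$ is large. The Zariski closure of the set of rational points with $m_S(P,D_2)\ge3h(P)+\varphi(h(P))$ therefore contains every $C_M$. These curves have distinct degrees, so the closure is all of $\PP^2$, and Theorem \ref{thm.Arith} is proved.

\end{document}
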